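\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\lar}{\longrightarrow}

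\begin{document}

\title[Deformations of rational $R$-matrices]{Deformations of rational
$R$-matrices and the classical Yang--Baxter equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all regular solutions of the quantum Yang--Baxter equation which
are close to the rational $R$-matrix of a real Yangian module, for an arbitrary
simple Lie algebra. Up to rescaling and deformations of the module, they form a
complex space locally isomorphic to the cone of non-degenerate classical
$r$-matrices with spectral parameter. In particular, all elliptic, trigonometric
and rational $r$-matrices are quantized by a single meromorphic family, and
every degeneration of classical $r$-matrices lifts to the quantum level.
\end{abstract}

\maketitle

\section{Introduction}

The classical Yang--Baxter equation is much better understood than the quantum
one. Quantization passes from the first to the second, but it produces formal
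series, and it does not tell whether a given numerical solution of the quantum
equation has a classical origin at all. In this article we show that near the
rational solutions the two equations are equivalent as problems of analytic
geometry.

Let $\fg$ be a simple complex Lie algebra and $\Omega\in\fg\otimes\fg$ its
Casimir element. The classical Yang--Baxter equation (CYBE) is
\begin{equation}\label{E:CYBE}
[r^{12}(u),r^{13}(u+v)]+[r^{12}(u),r^{23}(v)]+[r^{13}(u+v),r^{23}(v)]=0.
\end{equation}
Belavin and Drinfeld \cite{BD} proved that a non-degenerate solution with values
in $\fg\otimes\fg$ has, up to a factor, the polar part $\Omega/z$, and that it
is elliptic, trigonometric or rational. They listed the solutions of the first
two types, and Stolin \cite{Stolin} described those of the third.

Let $V$ be a vector space of dimension $n$ and $P$ the flip of $V\otimes V$.
The quantum Yang--Baxter equation (QYBE) for a function with values in
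$\End(V\otimes V)$ is
\begin{equation}\label{E:QYBE}
R^{12}(u)R^{13}(u+v)R^{23}(v)=R^{23}(v)R^{13}(u+v)R^{12}(u).
\end{equation}
A solution is \emph{regular} if $R(0)$ is a non-zero multiple of $P$. Up to a
scalar factor, it is then determined by $h=R(0)^{-1}R'(0)$, the Hamiltonian
density of an integrable spin chain. These Hamiltonians form an affine scheme
$\kH$. For $n=2$ its points are known, see \cite{LPR}. Sanatani, Shiraishi and
Ishii \cite{SSI} recently showed that a Hermitian $h$ comes from a regular
solution if and only if it satisfies the cubic equations of Reshetikhin. This
gives a test for integrability, but no description of the solutions.

\medskip

Following Polishchuk \cite{Po}, Burban and Kreussler \cite{BK} used vector
bundles on genus one fibrations to include certain elliptic, trigonometric and
rational solutions for $\mathfrak{sl}_n$ in one analytic family. Their method
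rests on the associative Yang--Baxter equation. It is confined to type $A$, and
even there it misses some trigonometric solutions \cite{Sch}. Our aim is to
construct a family which contains a quantization of \emph{every} non-degenerate
$r$-matrix, and to prove that this family is \emph{complete}. We need the
following data.
\begin{itemize}
\item The scheme $X$ of solutions of (CYBE) with polar part $\Omega/z$ for the
Lie algebra $\fg\oplus\CC$, taken modulo scalars. It is a cone with respect to
the action $(\lambda\cdot r)(z)=\lambda r(\lambda z)$. Its vertex $o$ is Yang's
solution $\Omega/z$.
\item An irreducible module $(V,\rho)$ over the Yangian of $\fg$ which is
\emph{real}, i.e.\ such that $V\otimes V$ is irreducible. It defines a rational
regular solution $R_\rho$ with Hamiltonian $h_\rho$.
\item The scheme $M$ of Yangian module structures on the $\fg$-module $V$, taken
modulo shifts, and a $\fg$-invariant complement $W$ to the normalizer of $\fg$
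in $\End(V)$.
\end{itemize}
Our main result is the following, see Theorems \ref{T:main} and \ref{T:limit}.

\medskip
\noindent
\emph{The scheme $X$ is of finite type, and there is a germ of a holomorphic map
$Q:M\times X\to\kH$ with the following properties.
\begin{itemize}
\item The map $(c,w,\rho',r)\mapsto c\,\Ad(e^w)\,Q(\rho',r)$ is an isomorphism
of germs of complex spaces
$$
\bigl(\CC^*\times W\times M\times X,\,(1,0,\rho,o)\bigr)\lar(\kH,h_\rho).
$$
\item Let $R(u;r)$ be the regular solution with Hamiltonian $Q(\rho,r)$. For
every $r\in X$ the function $\sR(z,\hbar)=R(z/\hbar;\hbar\cdot r)$ is
meromorphic for $z\in\CC$ and $\hbar$ in a disc around $0$, satisfies (QYBE),
and
$$
\sR(z,\hbar)=1+\hbar\,r(z)+O(\hbar^2).
$$
If $r$ depends holomorphically on further parameters, then $\sR$ is meromorphic
in all variables.
\end{itemize}}

\medskip

For example, let $\fg=\mathfrak{sl}_n$ and $V=\CC^n$. Then $M$ is a point,
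$W=0$, and $h_\rho$ is the Heisenberg Hamiltonian $P$ plus a constant. Hence,
\emph{up to the transformations $h\mapsto ah+b$, the Hamiltonians near $P$ which
come from regular solutions of (QYBE) correspond biholomorphically to the
classical $r$-matrices for $\mathfrak{gl}_n$ near $P/z$ with residue $P$, modulo
scalars.} No symmetry, ansatz or quasi-classical expansion is assumed on the
quantum side.

Several ingredients of the proof are known. Etingof and Kazhdan \cite{EK3}
quantized $r$-matrices with spectral parameter as formal series; see \cite{CWY}
for another approach to formal quantization. The idea of obtaining new solutions
by twisting the Yangian appears in \cite{KST}, and we rely on the quantization
of twists due to Halbout and Enriquez \cite{Ha,EH}. For constant $r$-matrices,
Artin approximation was already used in \cite[Theorem 5.5]{EK1}. We add two
arguments. The first shows that twisting gives \emph{all} deformations of
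$R_\rho$: an infinitesimal deformation is automatically a rational function, and
its growth at $u=\infty$ defines a filtration of the local ring of $\kH$ in
which (CYBE) is the leading term of (QYBE). The second uses Bernstein's
inequality to carry convergence from $u=0$ to $u=\infty$, where the classical
limit is taken.

\medskip

Section \ref{S:YBE} introduces the schemes $X$ and $\kH$. In Section
\ref{S:Yangian} we study infinitesimal deformations of $R_\rho$. The formal
version of our family is constructed in Section \ref{S:twist}, and its
completeness is proved in Section \ref{S:formal}. Section \ref{S:conv} deals
with convergence. Section \ref{S:summary} collects consequences and indicates
what remains open.

\medskip
\noindent
\emph{Notation}. We fix an invariant form $(\;,\;)$ on $\fg$ with orthonormal
basis $\{x_\alpha\}$, so that $\Omega=\sum x_\alpha\otimes x_\alpha$. The simply
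connected group with Lie algebra $\fg$ is denoted by $G$. We put
$\fa=\fg\oplus\CC1$, where $1$ is central, and $L=\End(V)$. We write
$y^{(1)}=y\otimes1$ and $y^{(2)}=1\otimes y$, and $\Ad(e^w)$ is conjugation by
$e^w\otimes e^w$. An \emph{Artin ring} is a finite-dimensional commutative local
$\CC$-algebra $A$. Its maximal ideal is $\fm$.

\section{Yang--Baxter equations}\label{S:YBE}

\subsection{The classical equation}

\begin{definition}
For a commutative $\CC$-algebra $A$, let $X(A)$ be the set of series
$$
r(z)=\frac{\Omega}{z}+\sum_{k\ge0}r_kz^k,\qquad r_k\in\fa\otimes\fa\otimes A,
$$
which satisfy \eqref{E:CYBE} and have no component along $1\otimes1$.
\end{definition}

This functor is represented by an affine scheme $X=\Spec(O)$, on which $G$ acts.
The equations are homogeneous if the entries of $r_k$ are given the
\emph{weight} $k+1$. Hence $O=\bigoplus_{p\ge0}O_p$ is graded, with $O_0=\CC$
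and $\dim O_p<\infty$. The grading corresponds to the action
$r\mapsto\lambda\cdot r$.

\begin{lemma}[compare \cite{BD}]\label{L:unitary}
Every $r\in X(A)$ is unitary, i.e.\ $r^{12}(z)=-r^{21}(-z)$.
\end{lemma}

\begin{proof}
The series $s(u)=r^{12}(u)+r^{21}(-u)$ has no pole. Exchange the first two
tensor factors in \eqref{E:CYBE}, substitute $(u,v)\mapsto(-u,u+v)$, and add the
result to \eqref{E:CYBE}. This gives $[s^{12}(u),r^{13}(u+v)+r^{23}(v)]=0$. The
residues at $u+v=0$ and $v=0$ show that $s^{12}$ commutes with $\Omega^{13}$ and
$\Omega^{23}$. So $s$ is a multiple of $1\otimes1$, and hence zero.
\end{proof}

\begin{remark}\label{R:points}
Thus a point of $X$ has the form $\bar r(z)+b(z)\otimes1-1\otimes b(-z)$, where
$\bar r$ has values in $\fg\otimes\fg$ and $b$ in $\fg$. Equation \eqref{E:CYBE}
says that $\bar r$ is a solution, and that
$$
[b(z),b(z')]=0,\qquad[\bar r(z-z'),\,b(z)^{(1)}+b(z')^{(2)}]=0.
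$$
In other words, $b$ is a commuting family of infinitesimal symmetries of
$\bar r$. Taking $b=0$, we see that $X$ contains all the solutions considered by
Belavin and Drinfeld, scaled to have residue $\Omega$.
\end{remark}

\subsection{The quantum equation}
Since $\tr P=n\ne0$, the scalar factor of a regular solution can be fixed by
prescribing its trace. We make this a part of the definition.

\begin{definition}
A \emph{regular solution} over a commutative $\CC$-algebra $A$ is a series
$R(u)\in(L\otimes L\otimes A)[[u]]$ which satisfies \eqref{E:QYBE}, $R(0)=nP$
and $\tr R(u)=n^2$. Its \emph{Hamiltonian} is $h=R(0)^{-1}R'(0)$.
\end{definition}

The solution $\Ad(e^w)R(cu)$ has Hamiltonian $c\Ad(e^w)h$. The next proposition
is essentially well known.

\begin{proposition}\label{P:ODE}
\begin{enumerate}
\item[(a)] The map $R\mapsto h$ identifies the functor of regular solutions with
a closed subscheme $\kH\subset L\otimes L$.
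\item[(b)] Near each point of $\{0\}\times\kH$, the series $R$ converges to a
holomorphic function of $(u,h)$.
\item[(c)] There is a rational map $\Psi$ from $L\otimes L$ to itself, regular
at $nP$, such that $R(2u)=\Psi(R(u))$ for all regular solutions. In particular,
regular solutions over $\CC$ are meromorphic on $\CC$.
\end{enumerate}
\end{proposition}

\begin{proof}
The series $K=PR/n$ satisfies $K(0)=1$, $K'(0)=h$, $\tr(PK)=n$ and
\begin{equation}\label{E:braid}
K^{12}(u)K^{23}(u+v)K^{12}(v)=K^{23}(v)K^{12}(u+v)K^{23}(u).
\end{equation}
Differentiating at $v=0$, we obtain Sutherland's equation
$$
K^{12}(K')^{23}-(K')^{12}K^{23}=h^{23}K^{12}K^{23}-K^{12}K^{23}h^{12}.
$$
Together with $\tr(PK')=0$, it is a linear system for $K'$. For $K=1$ its
operator is $Z\mapsto(Z^{23}-Z^{12},\tr(PZ))$, which is injective. By Cramer's
rule, $K'=\Phi(K,h)$, where $\Phi$ is linear in $h$, rational in $K$ and regular
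at $K=1$. Hence the Taylor coefficients of $K$ are universal polynomials in $h$,
which gives (a). The existence theorem for holomorphic differential equations
gives (b). For (c), put $v=u$ in \eqref{E:braid} and solve for $K(2u)$ in the
same way.
\end{proof}

\section{Infinitesimal deformations of rational solutions}\label{S:Yangian}

\subsection{The Yangian}
We recall some results of Drinfeld \cite{Dr}; detailed proofs can be found in
\cite{GTLW,GWX}. Let $\widetilde Y$ be generated by $U(\fg)$ and elements
$J(x)$, linear in $x\in\fg$, with the relations $[x,J(y)]=J([x,y])$. It is a
bialgebra in which $\fg$ is primitive and
$$
\Delta J(x)=J(x)^{(1)}+J(x)^{(2)}+\tfrac12[x^{(1)},\Omega].
$$
The \emph{shifts} $\sigma_u(x)=x$, $\sigma_uJ(x)=J(x)+ux$ are automorphisms. The
Yangian $Y$ is the quotient of $\widetilde Y$ by the ideal generated by a
certain $\fg$-submodule $\Pi$, and $\gr Y=U(\fg[t])$ for the filtration by the
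degree in $J$. For $\fg\ne\mathfrak{sl}_2$ the relations $\Pi$ are quadratic in
$J$ and $\Pi\cong\ker(\Lambda^2\fg\to\fg)$. For $\mathfrak{sl}_2$ they are
cubic, and $\Pi$ is irreducible of dimension five. We need only two properties:
\begin{equation}\label{E:Pi}
\Hom_\fg(\Pi,\fa)=0,\qquad
\text{the elements of $\Pi$ are primitive and shift invariant.}
\end{equation}
To see the second, give $x$ degree $1$ and $J(x)$ degree $2$. Then $\Pi$ has
degree $d=4$, respectively $d=6$, and the part of $\widetilde Y$ of degree less
than $d$ embeds into $Y$. For $\pi\in\Pi$, the elements
$\Delta\pi-\pi^{(1)}-\pi^{(2)}$ and $\sigma_u\pi-\pi$ involve only this part and
vanish in $Y\otimes Y$ and $Y$. Hence they are zero.

The universal $R$-matrix is a series in $Y^{\otimes2}[[u^{-1}]]$ of the form
\begin{equation}\label{E:univR}
\kR(u)=1+\frac{\Omega}{u}+\frac1{u^2}\Bigl(\frac{\Omega^2}2+
\sum_\alpha\bigl(x_\alpha\otimes J(x_\alpha)-J(x_\alpha)\otimes x_\alpha\bigr)
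\Bigr)+\dots
\end{equation}
It satisfies \eqref{E:QYBE} and conjugates $(\sigma_u\otimes1)\Delta$ into
$(\sigma_u\otimes1)\Delta^{\mathrm{op}}$. The latter property means that
$Z=\kR(u)$ satisfies, for all $x\in\fg$,
\begin{equation}\label{E:inter}
\begin{gathered}
{}[Z,x^{(1)}+x^{(2)}]=0,\\
Z\bigl(J(x)^{(1)}+J(x)^{(2)}+ux^{(1)}+\tfrac12[x^{(1)},\Omega]\bigr)=\\
=\bigl(J(x)^{(1)}+J(x)^{(2)}+ux^{(1)}-\tfrac12[x^{(1)},\Omega]\bigr)Z.
\end{gathered}
\end{equation}

From now on we fix a real irreducible representation $\rho:Y\to L=\End(V)$ of
finite dimension $n>1$. Such representations exist for every $\fg$; for example,
the fundamental ones are real, see \cite{GW}. Since $\fg$ acts non-trivially, we
may regard $\fa$ as a Lie subalgebra of $L$. For $x\in\fg$, let
$\varphi_x:L\to\CC$ be the multiple of $y\mapsto\tr(xy)$ which equals $(x,y)$ on
$\fg$.

\begin{definition}
Let $M\subset\Hom_\fg(\fg,L)$ be the closed subscheme of those maps $J$ which
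extend the $\fg$-module $V$ to a $Y$-module and satisfy $\varphi_x(J(y))=0$ for
all $x,y\in\fg$.
\end{definition}

The form $\varphi_x(J(y))$ is a multiple of $(x,y)$, so the last condition is
achieved by a unique shift. We assume that $\rho\in M$. By a \emph{deformation}
of $\rho$ over an Artin ring $A$ we mean a point $\rho'\in M(A)$ reducing to
$\rho$. Deformations of a regular solution are defined similarly.

\begin{lemma}\label{L:Rrho}
There is a polynomial $\tau\in\CC[u]$ with $\tau(0)\ne0$ such that the following
holds for every deformation $\rho'$ over $A$. The system \eqref{E:inter} in the
representation $\rho'$ has a unique rational solution $R_{\rho'}(u)$ of trace
$n^2$. It is a regular solution of (QYBE), proportional to
$(\rho'\otimes\rho')\kR(u)$. Moreover, $\tau'R_{\rho'}$ is a polynomial for some
$\tau'\in A[u]$ reducing to $\tau$.
\end{lemma}

\begin{proof}
For $\rho'=\rho$ and $u=0$, the system says that $PZ$ is an endomorphism of the
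irreducible module $V\otimes V$. So, with the trace condition added, the system
has full rank at this point. Choose a maximal minor which does not vanish there,
and let $\tau$ and $\tau'$ be its values at $\rho$ and $\rho'$. A scalar
multiple of $(\rho'\otimes\rho')\kR(u)$ is a solution. By Cramer's rule it is
the only one, and it is rational with denominator $\tau'$. Its value at $0$ is
$nP$, since $nP$ solves the system for $u=0$.
\end{proof}

The same formula shows that $R_{\rho'}(u)$ is a regular function of $(u,\rho')$
near the point $(0,\rho)\in\CC\times M$. For a series
$R=1+\Omega u^{-1}+C_{-2}u^{-2}+\dots$ we put
$$
J_R(x)=-(1\otimes\varphi_x)\bigl(C_{-2}-\Omega^2/2\bigr).
$$
By \eqref{E:univR} and the definition of $M$, we have
\begin{equation}\label{E:recover}
J_R=\rho'\circ J\qquad\text{for }R=R_{\rho'}.
\end{equation}

\begin{lemma}\label{L:inter}
Let $R=1+\sum_{k<0}C_ku^k$ have coefficients in $L\otimes L\otimes A$. Assume
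that $Z\in L\otimes L\otimes A\otimes\CC(u)$ satisfies
$$
Z^{12}R^{13}(u+v)R^{23}(v)=R^{23}(v)R^{13}(u+v)Z^{12}
$$
as a series in $v^{-1}$. Then $[Z^{12},C_{-1}^{13}+C_{-1}^{23}]=0$. If
$C_{-1}=\Omega$, then $Z$ satisfies \eqref{E:inter} with $J=J_R$.
\end{lemma}

\begin{proof}
The coefficient of $v^{-1}$ gives the first claim and the first equation in
\eqref{E:inter}. Put $E=C_{-2}-\Omega^2/2$. The coefficients of $v^{-2}$ in
$R^{13}R^{23}$ and $R^{23}R^{13}$ are
$$
E^{13}+E^{23}-u\Omega^{13}+\tfrac12(\Omega^{13}+\Omega^{23})^2
\pm\tfrac12[\Omega^{13},\Omega^{23}].
$$
The square commutes with $Z^{12}$ and can be dropped. Now apply $-\varphi_x$ to
the third factor, which sends $[\Omega^{13},\Omega^{23}]$ to $[x^{(1)},\Omega]$.
\end{proof}

\begin{lemma}\label{L:sym}
Let $C_{-1},C_{-2}$ be the coefficients of $R_\rho$ at infinity, and let
$y\in L$. Then $y^{(1)}+y^{(2)}$ commutes with $C_{-1}$ and $C_{-2}$ if and only
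if $y\in\fa$.
\end{lemma}

\begin{proof}
Elements of $\fa$ clearly have this property. Conversely,
$[y^{(1)},\Omega]=-[y^{(2)},\Omega]$ lies in $\fg\otimes L$, so $y$ normalizes
$\fg$. After subtracting an element of $\fg$, we may assume that $y$ commutes
with $\fg$. Then \eqref{E:univR} gives
$$
\sum[y,J(x_\alpha)]\otimes x_\alpha=\sum x_\alpha\otimes[y,J(x_\alpha)].
$$
Apply $1\otimes\varphi_x$. The right-hand side becomes zero, because
$\tr(x[y,y'])=\tr([x,y]y')=0$ for all $y'$. Hence $y$ commutes with $\rho(Y)$
and is a scalar.
\end{proof}

We shall use this lemma in the following form. Let $L'$ be a complement to $\fa$
in $L$, and let $C_{-1},C_{-2}$ be lifted to a local $\CC$-algebra with residue
field $\CC$. Then the map
\begin{equation}\label{E:split}
y\longmapsto\bigl([y^{(1)}+y^{(2)},C_{-1}],\,[y^{(1)}+y^{(2)},C_{-2}]\bigr)
\end{equation}
is \emph{split injective} on the free module generated by $L'$.

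\subsection{Rationality}
The next result allows us to expand at $u=\infty$ a deformation which is given
as a power series at $u=0$.

\begin{proposition}\label{P:rational}
Every deformation $R$ of $R_\rho$ over an Artin ring $A$ is a rational function
of $u$.
\end{proposition}

\begin{proof}
We use induction on $\dim A$. Let $0\ne\varepsilon\in\fm$ satisfy
$\fm\varepsilon=0$. Since $R$ is rational modulo $\varepsilon$, there is
$d\in\CC[u]$ with $d(0)\ne0$ such that $dR=T+\varepsilon s$, where $T$ is a
polynomial over $A$ and $s\in(L\otimes L)[[u]]$. The series $\tr s$ is a
polynomial. Equation \eqref{E:QYBE} for $dR$ says that $\alpha+\beta+\gamma$ is
a polynomial in $u$ and $v$, where $\alpha,\beta,\gamma$ collect the terms
containing $s^{12}(u)$, $s^{13}(u+v)$ and $s^{23}(v)$ respectively. In
particular, with $T_0=dR_\rho$,
$$
\alpha=s^{12}(u)T_0^{13}(u+v)T_0^{23}(v)-T_0^{23}(v)T_0^{13}(u+v)s^{12}(u)
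=\sum_j\alpha_j(u)v^j,
$$
and the sum is finite.

For large $m$, the operator $(\partial_u-\partial_v)^m$ annihilates $\beta$, and
$\partial_u^m$ annihilates $\gamma$ and any given polynomial. Hence
$\partial_u^m(\partial_u-\partial_v)^m\alpha=0$. The coefficient of $v^j$ in
this equation expresses $\partial_u^{2m}\alpha_j$ through derivatives of the
$\alpha_i$ with $i>j$. By descending induction, all $\alpha_j$ are polynomials.

Thus $s$ solves a linear system over $\CC(u)$, obtained by prescribing the
$\alpha_j$ and the trace. By Lemma \ref{L:inter} and \eqref{E:recover}, a
rational solution of the homogeneous system is a traceless solution of
\eqref{E:inter}. It vanishes by Lemma \ref{L:Rrho}. So the system has full rank,
and $s$ is rational.
\end{proof}

\subsection{Deformations which tend to the identity}
Let $L^\fg$ be the centralizer of $\fg$ in $L$. The normalizer is
$\fg\oplus L^\fg$, and we choose a decomposition of $G$-modules
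$L=\fg\oplus L^\fg\oplus W$. The next proposition is a version over Artin rings
of Drinfeld's theorem \cite{Dr} that rational solutions come from Yangian
modules.

\begin{proposition}\label{P:bounded}
Let $R$ be a deformation of $R_\rho$ over $A$ with $R(u)=1+O(u^{-1})$ at
infinity. Then
$$
R(u)=\Ad(e^w)R_{\rho'}(cu)
$$
for unique $c\in1+\fm$ and $w\in W\otimes\fm$ and a unique deformation $\rho'$
of $\rho$.
\end{proposition}

\begin{proof}
Write $R=1+\sum_{k<0}C_ku^k$ and consider the Lie algebra
$$
\fs=\{y\in L\otimes A\mid[y^{(1)}+y^{(2)},R(u)]=0\}.
$$
By Lemma \ref{L:inter} with $Z=R(u)$, we have $C_{-1}\in\fs\otimes L$. So $\fs$
contains $1$ and the elements $(1\otimes\varphi_x)C_{-1}$, which together reduce
to a spanning set of $\fa$. On the other hand, $\fs\cap(L'\otimes A)=0$ by the
injectivity of \eqref{E:split}. Hence $\fs$ is a free direct summand of
$L\otimes A$ reducing to $\fa$, and its traceless part is a flat deformation of
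the subalgebra $\fg\subset L$.

Since $H^2(\fg,\fg)=0$ and $H^1(\fg,L)=0$, an element of $\exp(L\otimes\fm)$
conjugates $\fa\otimes A$ into $\fs$. It is unique up to the subgroup
$\exp((\fg\oplus L^\fg)\otimes\fm)$, so exactly one such element has the form
$e^w$ with $w\in W\otimes\fm$. Conjugating $R$, we may assume that
$\fs=\fa\otimes A$. In particular, $R$ is $\fg$-invariant.

The expansion of \eqref{E:QYBE} at $u=\infty$ for fixed $v$ gives
$[R^{23}(v),C_{-1}^{12}+C_{-1}^{13}]=0$. So $C_{-1}$ lies in
$\fa\otimes\fa\otimes A$. Being invariant and traceless, it equals
$c^{-1}\Omega$ for a unique $c\in1+\fm$. Rescaling $u$, we may assume that
$c=1$.

The map $J_R$ is $\fg$-equivariant, so it defines a representation
$\rho':\widetilde Y\to L\otimes A$. It reduces to $\rho$ by \eqref{E:recover}.
By Lemma \ref{L:inter}, $R(u)$ intertwines $(\sigma_u\otimes1)\Delta(y)$ and
$(\sigma_u\otimes1)\Delta^{\mathrm{op}}(y)$ in this representation for the
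generators $y$ of $\widetilde Y$, and hence for all $y$. Taking $y\in\Pi$ and
using the second part of \eqref{E:Pi}, we get $\rho'(\Pi)\subset\fs$. By the
first part, $\rho'(\Pi)=0$. So $\rho'$ is a representation of $Y$. A shift does
not change the system \eqref{E:inter}, hence we may assume that $\rho'\in M(A)$.
Now $R=R_{\rho'}$ by Lemma \ref{L:Rrho}.

For uniqueness, note that in any presentation of $R$ as in the proposition, $w$
is recovered from $\fs$, then $c$ from $C_{-1}$, and then $\rho'$ from
\eqref{E:recover}.
\end{proof}

\section{Twisting by the universal classical $r$-matrix}\label{S:twist}

A \emph{twist} of a Lie bialgebra $(\mathfrak b,\delta)$ is an element
$f\in\Lambda^2\mathfrak b$ such that the sum of the cyclic permutations of
$[f^{13},f^{23}]-(\delta\otimes1)f$ is zero. Our $f$ is the negative of the one
in \cite{EH}.

\begin{theorem}[see \cite{EK1,EK2} and \cite{EH}]\label{T:EK}
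To a Lie bialgebra $\mathfrak b$ one can attach a Hopf algebra structure
$U_\hbar(\mathfrak b)$ on $\Sym(\mathfrak b)[[\hbar]]$ which quantizes it. To a
twist $f$ one can attach an element $F=1+\hbar F_{(1)}+O(\hbar^2)$ of
$U_\hbar(\mathfrak b)^{\otimes2}$ such that
\begin{equation}\label{E:cocycle}
F^{12}\,(\Delta\otimes1)F=F^{23}\,(1\otimes\Delta)F,\qquad
F_{(1)}^{21}-F_{(1)}=f.
\end{equation}
The coefficients of $\hbar^k$ in the product, the coproduct and $F$ are given by
universal formulae in the bracket, $\delta$ and $f$, of total degree $k$ in
$\delta$ and $f$.
\end{theorem}

Since the formulae are universal, i.e.\ given by morphisms of props, the theorem
applies over any commutative $\CC$-algebra. The constructions are functorial and
commute with base change.

We take $\mathfrak b=\fa[t]=\fg[t]\oplus\CC[t]$ with the cobracket
$$
\delta(y)=\Bigl[y(t_1)^{(1)}+y(t_2)^{(2)},\frac{\Omega}{t_1-t_2}\Bigr].
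$$
If $t$ and $\hbar$ have degree one, then $\hbar\delta$ has degree zero. So
$\Sym(\fa[t])[\hbar]$ is a graded Hopf algebra over $\CC[\hbar]$. Let $Y_\fa$ be
its specialization at $\hbar=1$.

\begin{lemma}\label{L:Ya}
There is an isomorphism of Hopf algebras $Y_\fa\cong Y\otimes\Sym(\CC[t])$,
where $\CC[t]$ is primitive. On $Y$, the automorphism induced by $t\mapsto t+u$
is $\sigma_u$, and the action of $G$ induced by functoriality is the adjoint
one.
\end{lemma}

\begin{proof}
The graded Hopf algebra $\Sym(\fg[t])[\hbar]$ is a homogeneous quantization of
$\fg[t]$. By Drinfeld's uniqueness theorem (\cite[Theorem 2]{Dr}, \cite{GWX}),
every such quantization is isomorphic to the Rees algebra of $Y$. Its part of
degree zero is $U(\fg)$. Translation by $u$ fixes this part and adds to $J(x)$
the product of $u$ with an element of degree zero. Reduction modulo $\hbar$
shows that this element is $x$.

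A graded Hopf automorphism which is the identity modulo $\hbar$ fixes $\fg$ and
adds to $J(x)$ a primitive element of $\hbar U(\fg)$. So it is a shift. The two
actions of $G$ agree modulo $\hbar$ and commute with the shifts. Hence they
differ by a homomorphism $G\to\CC$, which must be trivial.

By functoriality, $\Sym(\CC[t])[[\hbar]]$ with its usual structure is a Hopf
subalgebra. It remains to show that each $0\ne\zeta\in\CC[t]$ commutes with
$U=U_\hbar(\fg[t])$. The Hopf algebra $U_\hbar(\fg[t]\oplus\CC\zeta)$ is graded
by the degree in $\zeta$, because rescaling $\zeta$ is an automorphism. Its part
of degree one is the free module $U\zeta$, as one sees modulo $\hbar$. Hence
$\zeta y=\theta(y)\zeta$ for an algebra endomorphism $\theta$ of $U$. Applying
$\Delta$ gives $(\theta\otimes1)\Delta=\Delta\theta$. Therefore
$\theta=(\epsilon\theta\otimes1)\Delta$, where $\epsilon$ is the counit. The
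generators $x$ and $J(x)$ are sums of commutators, so the character
$\epsilon\theta$ equals $\epsilon$. Thus $\theta$ is the identity.
\end{proof}

We denote by $\sigma_u$ also the automorphism of $Y_\fa$ induced by
$t\mapsto t+u$. Extend a representation $\rho'\in M$ to $Y_\fa$ by letting
$\zeta\in\CC[t]$ act as $\zeta(0)$, and write $V(u)$ for the representation
$\rho'\sigma_u$. Then $PR_{\rho'}(u_1-u_2)$ is a morphism of $Y_\fa$-modules
$V(u_1)\otimes V(u_2)\to V(u_2)\otimes V(u_1)$.

Now let $r\in X(O)$ be the universal solution, and put
$$
f=r(t_1-t_2)-\frac{\Omega}{t_1-t_2}=\sum_{k\ge0}r_k(t_1-t_2)^k.
$$
Over each quotient $O/O_{>p}$ this is a finite sum. It is skew by Lemma
\ref{L:unitary}. Since $\Omega/z$ satisfies \eqref{E:CYBE}, the same equation
for $r$ says precisely that $f$ is a twist of $\fa[t]$. Theorem \ref{T:EK} gives
an element $F=\sum_pF_{[p]}$, where $F_{[p]}$ has coefficients in $O_p$.

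The component of $\hbar f$ of weight $p$ has degree $p$ in $t$ and $\hbar$.
Hence the same holds for $F_{[p]}$. In particular, $F_{[0]}=1$ and each
$F_{[p]}$ is a polynomial in $\hbar$, so we can put $\hbar=1$. Moreover, $f$ and
hence $F$ are invariant under simultaneous translations and under $G$. Therefore
$F$ acts on $V(u_1)\otimes V(u_2)$ by an operator $F(u)$ depending only on
$u=u_1-u_2$. Its components $F_{[p]}(u)$ are polynomials in $u$ and $\rho'$.

An element of $\Sym(\fa[t])$ of degree $j$ in $t$ acts on $V(u)$ by a polynomial
of degree at most $j$, whose term of degree $j$ is obtained by evaluation at
$t=u$. Together with \eqref{E:cocycle}, this shows for $p\ge1$ that
\begin{equation}\label{E:Flead}
F_{[p]}(u)=O(u^{p-1}),\qquad
F_{[p]}^{21}(-u)-F_{[p]}(u)=r_{p-1}u^{p-1}+O(u^{p-2}).
\end{equation}

\begin{proposition}\label{P:T}
Let $T(u)=\sum_pT_{[p]}(u)$ be the scalar multiple of trace $n^2$ of
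$$
F^{21}(-u)\,R_{\rho'}(u)\,F(u)^{-1}.
$$
Modulo each $O_{>p}$, it is a regular solution of (QYBE). It is
$G$-equivariant, and its Hamiltonian depends regularly on $\rho'$ near $\rho$.
Furthermore,
\begin{equation}\label{E:Tlead}
T_{[0]}=R_{\rho'},\qquad T_{[p]}(u)=r_{p-1}u^{p-1}+O(u^{p-2})\quad(p\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Put $K=PR_{\rho'}/n$ and $K_F(u)=F(-u)K(u)F(u)^{-1}$. Let $F_3$ be the common
value of the two sides of the first equation in \eqref{E:cocycle}. Since $K$ is
a morphism of modules, $K^{12}$ commutes with the action of $(\Delta\otimes1)F$
on the modules $V(u_i)\otimes V(u_j)\otimes V(u_k)$, and $K^{23}$ with that of
$(1\otimes\Delta)F$. Hence $K_F^{12}=F_3K^{12}F_3^{-1}$ and
$K_F^{23}=F_3K^{23}F_3^{-1}$, where $F_3$ acts on the target and $F_3^{-1}$ on
the source. So $K_F$ satisfies \eqref{E:braid}, and clearly $K_F(0)=1$.

Before normalization, \eqref{E:Tlead} follows from \eqref{E:Flead} and
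$R_{\rho'}=1+O(u^{-1})$. As the $r_k$ are traceless, the component of weight $p$
of the normalizing factor is $O(u^{p-2})$. So this factor does not affect
\eqref{E:Tlead}. The other claims hold by construction.
\end{proof}

\section{The formal classification}\label{S:formal}

Let $S$ be the completed local ring of $\kH$ at $h_\rho$, with maximal ideal
$\fm_S$, and let $R$ be the universal regular solution over $S$. By Proposition
\ref{P:rational}, $R$ can be expanded at infinity over each Artin quotient of
$S$. We obtain traceless tensors $C_k\in L\otimes L\otimes S$ with
$$
R(u)=1+\sum_{k\in\ZZ}C_ku^k.
$$
For $k\ge0$ their entries lie in $\fm_S$, and they tend to zero $\fm_S$-adically
as $k\to+\infty$.

\begin{definition}
For $k\ge0$, give the entries of $C_k$ the weight $k+1$. Let $I_p\subset S$ be
the ideal generated by the monomials in these entries of weight at least $p$.
For $p\le0$ this means $I_p=S$.
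\end{definition}

We have $I_pI_{p'}\subset I_{p+p'}$, and the entries of $C_k$ lie in $I_{k+1}$
for all $k\in\ZZ$. A monomial of large weight has either many factors or a
factor with large $k$. So for each $j$ we have $I_p\subset\fm_S^j$ if $p\gg0$.
Since all ideals of $S$ are closed, $S$ is separated and complete for this
filtration.

Let $B$ be the completed local ring of $\CC^*\times W\times M$ at $(1,0,\rho)$,
with tautological point $(c,w,\rho')$. Put
$$
\kO=\prod_{p\ge0}B\otimes O_p,
$$
filtered by the ideals $\kO_{\ge p}$. By Proposition \ref{P:T}, the series
$\Ad(e^w)T(cu)$ is a regular solution over $\kO$. It defines a local
homomorphism $q:S\to\kO$. By \eqref{E:Tlead},
\begin{equation}\label{E:q}
q(C_k)\equiv c^k\Ad(e^w)r_k\pmod{\kO_{\ge k+2}}\qquad(k\ge0).
\end{equation}
In particular, $q(I_p)\subset\kO_{\ge p}$.

\begin{theorem}\label{T:formal}
The map $q$ is an isomorphism of filtered rings.
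\end{theorem}

\begin{proof}
By completeness, it suffices to show that $\gr q:\gr S\to B\otimes O$ is
bijective. Identities involving infinitely many $C_k$ are to be read in the
Artin quotients of $S$. This is sufficient, because the ideals $I_p$ are closed.

\smallskip
\noindent
\underline{Step 1}. The ring $S/I_1$ pro-represents the deformations of $R_\rho$
of the form $1+O(u^{-1})$. By Proposition \ref{P:bounded}, $q$ induces an
isomorphism $S/I_1\cong B$. In particular, $\gr S$ is a $B$-algebra.

Lift $c$ and $w$ to $S$, and write
$$
\Ad(e^{-w})R(u/c)=1+\sum_kD_ku^k.
$$
This is a regular solution, congruent to $R_{\rho'}$ modulo $I_1$. For $k\ge0$,
let $s_k$ be the class of $D_k$ in $L\otimes L\otimes I_{k+1}/I_{k+2}$. The
entries of the $s_k$ generate $\gr S$ over $B$, and $(\gr q)(s_k)=r_k$ by
\eqref{E:q}. We claim that
$$
s(z)=\frac\Omega z+\sum_{k\ge0}s_kz^k\quad\text{ belongs to }X(\gr S).
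$$

\noindent
\underline{Step 2}. Expand \eqref{E:QYBE} for this solution at $v=\infty$, with
$u$ fixed, and take the coefficient of $v^k$ for some $k\ge0$. Consider the
product of the factors with indices $13$ and $23$. A linear term $D_l$
contributes only if $l\ge k$. A product $D_lD_m$ contributes only if $l+m\ge k$,
and then its entries lie in $I_{k+2}$. So modulo $I_{k+2}$ we obtain
$$
[R_{\rho'}^{12}(u),\,s_k^{13}+s_k^{23}]=0.
$$
For $R_{\rho'}$, the map \eqref{E:split} vanishes on $\fa\otimes B$ and is split
injective on $L'\otimes B$. Hence the first tensor factor of $s_k$ lies in
$\fa$. The expansion at $u=\infty$ gives the same for the second factor. Since
$s_k$ is traceless, it has no component along $1\otimes1$.

\smallskip
\noindent
\underline{Step 3}. Now substitute $(u,v)\mapsto(\lambda u,\lambda v)$ in
\eqref{E:QYBE} and expand at $\lambda=\infty$. The constant and linear terms in
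the $D_k$ cancel. For $d\ge-2$, the coefficient of $\lambda^d$ is
\begin{multline*}
\sum_{k+l=d}\Bigl([D_k^{12},D_l^{13}]u^k(u+v)^l+[D_k^{12},D_l^{23}]u^kv^l+\\
+[D_k^{13},D_l^{23}](u+v)^kv^l\Bigr)+(\text{cubic terms})=0.
\end{multline*}
A cubic term $D_kD_lD_m$ has $k+l+m=d$, so its entries lie in $I_{d+3}$. The
same holds for a quadratic term with an index at most $-2$, because the other
index is then at least $d+2$. The remaining terms have entries in $I_{d+2}$, and
$D_{-1}\equiv\Omega$ modulo $I_1$. The resulting identity in $I_{d+2}/I_{d+3}$
is exactly the component of degree $d$ of \eqref{E:CYBE} for $s$. This proves
the claim.

\smallskip
\noindent
\underline{Step 4}. The point $s$ defines a surjective homomorphism of
$B$-algebras $\kappa:B\otimes O\to\gr S$ with $\kappa(r_k)=s_k$. By Step 1,
$(\gr q)\circ\kappa$ is the identity. Hence both maps are bijective.
\end{proof}

\begin{corollary}\label{C:poles}
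\begin{enumerate}
\item[(a)] The scheme $X$ is of finite type, and $\kO$ is the completed local
ring of $\CC^*\times W\times M\times X$ at $(1,0,\rho,o)$.
\item[(b)] If $R$ is a deformation of $R_\rho$ over an Artin ring with
$\fm^{p+1}=0$, then $\tau^{p+1}R$ is a polynomial in $u$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The noetherian local ring $S$ maps onto $O/(O_{>0}^2+O_{>p})$ for every $p$.
Hence $O_{>0}/O_{>0}^2$ is finite-dimensional, and $O$ is finitely generated.

(b) By Theorem \ref{T:formal}, $R$ is a specialization of $\Ad(e^w)T(cu)$. Over
an Artin ring, $F(u)^{\pm1}$ and $\tau'R_{\rho'}$ are polynomials. So
$R=n^2\widetilde T/\tr\widetilde T$ for a polynomial $\widetilde T$ reducing to
$\tau R_\rho$. We have $\tr\widetilde T=n^2(\tau+\nu)$ with $\nu\in\fm[u]$, and
$\tau^{p+1}/(\tau+\nu)$ is a polynomial.
\end{proof}

\section{Convergence}\label{S:conv}

We do not claim that the series $T$ converges. Instead, we replace it by a
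convergent family with the same leading terms. We use the equivariant form of
Artin's approximation theorem \cite{Ar}, due to Bierstone and Milman \cite{BM}:
\emph{let a complex reductive group act linearly on the variables $\xi$ and $y$.
If a system of analytic equations $\Phi(\xi,y)=0$ has an equivariant formal
solution $y(\xi)$, then it has an equivariant convergent solution with the same
constant term.} A germ is called equivariant if its Taylor series is.

\begin{theorem}\label{T:main}
There is a $G$-equivariant germ of a holomorphic map
$Q:(M\times X,(\rho,o))\to(\kH,h_\rho)$ such that $Q(\rho',o)$ is the
Hamiltonian of $R_{\rho'}$, and such that
$$
\bigl(\CC^*\times W\times M\times X,(1,0,\rho,o)\bigr)\lar(\kH,h_\rho),\qquad
(c,w,\rho',r)\mapsto c\Ad(e^w)Q(\rho',r),
$$
is an isomorphism of germs of complex spaces. The induced map
$\tilde q:S\to\kO$ is a filtered isomorphism satisfying \eqref{E:q}.
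\end{theorem}

\begin{proof}
Choose $d\ge1$ such that $O$ is generated in weights at most $d$. Embed
$M\times X$ equivariantly into a $G$-module with coordinates $\xi$, so that
$(\rho,o)$ is the origin. Let $\eta(\xi)$ be a vector of equations for
$M\times X$, let $\mu(\xi)$ be a vector of polynomials inducing generators of
the ideal $O_{>d}$, and let $\chi$ be a vector of equations for
$\kH\subset L\otimes L$. We take all three to be equivariant maps into
finite-dimensional $G$-modules.

Let $\hat h$ be the Hamiltonian of $T$. By Proposition \ref{P:T}, its part of
weight at most $d$ is the restriction of a convergent map $h_d(\xi)$. So there
are matrices of formal series $y_1(\xi)$ and $y_2(\xi)$ such that $h_d+y_1\mu$
restricts to $\hat h$ and
$$
\chi\bigl(h_d(\xi)+y_1\mu(\xi)\bigr)=y_2\,\eta(\xi).
$$
Averaging successively over a maximal compact subgroup of $G$, we make $h_d$,
$y_1$ and $y_2$ equivariant. By the approximation theorem, the displayed system
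has a convergent equivariant solution $(\tilde y_1,\tilde y_2)$. The map
$Q=h_d+\tilde y_1\mu$ sends $M\times X$ into $\kH$, and $Q\equiv\hat h$ modulo
$\kO_{>d}$.

Therefore the endomorphism $\tilde q\,q^{-1}$ of $\kO$ is the identity modulo
$\kO_{>d}$. By the choice of $d$, it preserves the filtration and induces the
identity on $\gr\kO$. So $\tilde q$ is a filtered isomorphism with
$\gr\tilde q=\gr q$. Finally, a holomorphic germ which induces an isomorphism of
completed local rings is an isomorphism.
\end{proof}

Let $R(u;r)$ be the regular solution with Hamiltonian $Q(\rho,r)$. For any
$r\in X$, the point $\hbar\cdot r$ tends to $o$ as $\hbar\to0$. Hence
$$
\sR(z,\hbar)=R(z/\hbar;\hbar\cdot r)
$$
is defined for small $\hbar\ne0$, and it is a solution of (QYBE) meromorphic in
$z\in\CC$. Its behaviour for $\hbar\to0$ is not obvious, since $z/\hbar$ leaves
the domain controlled by Proposition \ref{P:ODE}(b).

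\begin{theorem}\label{T:limit}
For every $r\in X(\CC)$ there is $\lambda_0>0$ such that $\sR$ extends to a
meromorphic function on $\CC\times\{|\hbar|<\lambda_0\}$. For $z$ outside a
discrete set,
$$
\sR(z,\hbar)=1+\hbar\,r(z)+O(\hbar^2).
$$
If $r$ depends holomorphically on a point $t$ of a complex manifold, then
$\lambda_0$ can be chosen locally uniformly in $t$, and $\sR$ is meromorphic in
$(z,\hbar,t)$.
\end{theorem}

\begin{proof}
\underline{Step 1}. Choose $\varepsilon,\lambda_0>0$ such that
$R(u;\lambda\cdot r)$ is holomorphic near the closed polydisc
$|u|\le\varepsilon$, $|\lambda|\le\lambda_0$. By Proposition \ref{P:ODE}(c), it
is meromorphic on $\CC\times\{|\lambda|<\lambda_0\}$. Write
\begin{equation}\label{E:series}
R(u;\lambda\cdot r)=R_\rho(u)+\sum_{p\ge1}\lambda^pR_{[p]}(u).
\end{equation}
The coefficients are rational by Proposition \ref{P:rational}. Since $\tilde q$
satisfies \eqref{E:q},
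\begin{equation}\label{E:Rlead}
R_{[p]}(u)=r_{p-1}u^{p-1}+O(u^{p-2}).
\end{equation}
Put $m=\deg\tau$. By Corollary \ref{C:poles}(b), applied over
$\CC[\lambda]/(\lambda^{p+1})$, the function $\tau^{p+1}R_{[p]}$ is a
polynomial. Its degree is at most $m(p+1)+p-1$.

\smallskip
\noindent
\underline{Step 2}. By Cauchy's inequality, $\|R_{[p]}(u)\|$ is bounded by a
constant multiple of $\lambda_0^{-p}$ for $|u|\le\varepsilon$. A polynomial
$\psi$ of degree at most $j$ satisfies Bernstein's inequality
$$
|\psi(u)|\le\max(1,|u|/\varepsilon)^j\sup_{|u'|\le\varepsilon}|\psi(u')|,
$$
which is the maximum principle for $\psi(u)/u^j$. Applying it to the entries of
$\tau^{p+1}R_{[p]}$, we find a constant $C$ such that for all $p\ge1$ and all
$u$ with $\tau(u)\ne0$,
\begin{equation}\label{E:bound}
\|R_{[p]}(u)\|\le\beta(u)^{p+1}(1+|u|)^{p-1},\qquad
\beta(u)=C\,\frac{(1+|u|)^m}{|\tau(u)|}.
\end{equation}
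Hence \eqref{E:series} converges locally uniformly on the open set
$$
\tau(u)\ne0,\qquad|\lambda|<\lambda_0,\qquad|\lambda|\,\beta(u)(1+|u|)<1.
$$
This set is connected and contains $(0,0)$. So the sum equals the meromorphic
function $R(u;\lambda\cdot r)$ on all of it.

\smallskip
\noindent
\underline{Step 3}. The function $\beta$ is bounded by some $\beta_0$ near
$u=\infty$. Let $\delta>0$ be small, and consider the domain $0<|z|<\delta$,
$|\hbar|<\delta|z|$. By \eqref{E:Rlead}, the function $\hbar^pR_{[p]}(z/\hbar)$
is holomorphic there, including the points with $\hbar=0$, and it equals
$\hbar\,r_{p-1}z^{p-1}+O(\hbar^2)$. By \eqref{E:bound}, its norm is at most
$$
\beta_0^{p+1}\,|\hbar|\,(|\hbar|+|z|)^{p-1}.
$$
So the series converges uniformly on this domain. As
$R_\rho(z/\hbar)=1+\hbar\Omega/z+O(\hbar^2)$, we conclude that $\sR$ is
holomorphic there and equals $1+\hbar\,r(z)+O(\hbar^2)$.

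\smallskip
\noindent
\underline{Step 4}. Thus $\sR$ is meromorphic on
$\{0<|z|<\delta\}\times\{|\hbar|<\lambda_0\}$. The denominator of $\Psi$ does
not vanish identically on $\sR$, because $\sR(0,\hbar)=nP$ for $\hbar\ne0$. So
the identity $\sR(2z,\hbar)=\Psi(\sR(z,\hbar))$ extends $\sR$ meromorphically to
all $z\ne0$. Only the point $(0,0)$ remains, and Levi's extension theorem
applies to it. The restriction of $(\sR-1)/\hbar$ to $\hbar=0$ is a meromorphic
function on $\CC$ which equals $r$ near $0$.

All constants above are locally uniform in $r$. Hence the same proof applies to
families.
\end{proof}

Conversely, our family contains all quantizations which deform $R_\rho$.

\begin{corollary}\label{C:unique}
Let $R_\rho(u)+\sum_{p\ge1}\hbar^pR_{[p]}(u)$ be a holomorphic family of regular
solutions with classical limit $r\in X$, in the sense that \eqref{E:Rlead}
holds. Then its Hamiltonian is
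$$
c(\hbar)\Ad(e^{w(\hbar)})\,Q\bigl(\rho'(\hbar),\hbar\cdot\tilde r(\hbar)\bigr)
$$
for a unique holomorphic curve $(c,w,\rho',\tilde r)$ in
$\CC^*\times W\times M\times X$ through $(1,0,\rho,r)$.
\end{corollary}

\begin{proof}
Theorem \ref{T:main} gives a unique holomorphic curve through $(1,0,\rho,o)$. By
\eqref{E:Rlead}, the corresponding homomorphism $S\to\CC[[\hbar]]$ maps $C_k$ to
$\hbar^{k+1}r_k+O(\hbar^{k+2})$ for $k\ge0$, and hence $I_p$ into $(\hbar^p)$.
Since $\tilde q$ is a filtered isomorphism satisfying \eqref{E:q}, the $k$-th
coefficient of the $X$-component of the curve is also
$\hbar^{k+1}r_k+O(\hbar^{k+2})$. This component therefore has the form
$\hbar\cdot\tilde r(\hbar)$ with $\tilde r(0)=r$.
\end{proof}

\section{Summary}\label{S:summary}

For every simple Lie algebra $\fg$ and every real Yangian module $V$ we have
obtained the following results.

\medskip
\noindent
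$\bullet$ Every regular solution of (QYBE) whose Hamiltonian is close to
$h_\rho$ is, after a rescaling of $u$ and a conjugation, the solution attached
to a unique pair $(\rho',r)\in M\times X$ close to $(\rho,o)$. By Remark
\ref{R:points}, this reduces the classification of such solutions to the
classical one of Belavin, Drinfeld and Stolin.

\medskip
\noindent
$\bullet$ Assume that $V$ is irreducible over $\fg$, with highest weight a
multiple of a fundamental weight. Then $\Hom_\fg(\fg,L)$ is one-dimensional, so
$M$ is a reduced point. In this case $(\kH,h_\rho)$ is the product of $(X,o)$
with a smooth germ. In particular, the integrable deformations of the isotropic
chain do not depend on such $V$. For $\mathfrak{sl}_2$, they are the same for
all spins as for spin $\frac12$.

\medskip
\noindent
$\bullet$ Every non-degenerate classical $r$-matrix has a meromorphic
quantization in $V$, whether or not it lifts to the associative Yang--Baxter
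equation. Every holomorphic family in $X$ lifts to a meromorphic family of
quantum $R$-matrices. This includes all degenerations in $X$ of elliptic
solutions to trigonometric ones and of trigonometric solutions to rational ones.

\medskip

The map $Q$ is neither unique nor explicit, and we have not determined the
periods of the quantized solutions. The classification is local. It describes an
open part of each irreducible component of $\kH$ through $h_\rho$, and gives no
information about the other components, or about solutions which are not of
difference form.

\end{document}
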